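# Extensions of Lie–Rinehart algebras and Bott's vanishing theorem for Hölder foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bott's obstruction to integrability is present for foliations of class $C^2$ and absent for those of class $C^1$. It is shown to persist in every intermediate class: the rational Pontryagin ring of the normal bundle of a codimension $q$ foliation of class $C^{1+\alpha}$ vanishes in degrees greater than $2q/\alpha$. Hence, for $q\ge 2$ and $r\ge1$, Haefliger's space $B\bar\Gamma_q^r$ is contractible only when $r=1$. The proof rests on the classical Chern–Weil construction. It applies to arbitrary Hölder foliated bundles, and examples show that for these the exponent cannot be improved in general.

## Introduction

Let $q$ be a positive integer, and let $r\geq 1$ be a real number. We write $B\Gamma^r_q$ for Haefliger's classifying space of codimension $q$ foliations of class $C^r$, and $B\bar\Gamma^r_q$ for the homotopy fibre of the map $B\Gamma_q^r\to B\mathrm{GL}(q,\mathbb R)$ which classifies the normal bundle. The homotopy of this fibre carries the obstructions to deforming a plane field into a foliation.

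Bott [1] discovered that, for $r\ge2$, the rational Pontryagin ring of the normal bundle vanishes in degrees greater than $2q$. His proof differentiates the holonomy twice. Tsuboi [16] showed that some such hypothesis is indispensable: *the space $B\bar\Gamma^1_q$ is contractible.* By the existence theorem of Thurston [15], a plane field of codimension at least two on a closed manifold is therefore always homotopic to a $C^1$ foliation. See [8] for a survey.

These two theorems leave open what happens for $r=1+\alpha$ with $0<\alpha<1$. Hurder and Katok [9] extended the Godbillon–Vey invariant, in codimension one, to exponents $\alpha>1/2$, and Tsuboi [17] showed that it does not extend to exponents $\alpha<1/2$. Arguments of this kind concern the classes just beyond Bott's bound, and in codimension $q$ they require $\alpha>q/(q+1)$. We know of no earlier obstruction for smaller exponents. Thus it was conceivable that Tsuboi's theorem holds for some $r>1$. We shall see that, for $q\ge2$, it never does.

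The paper is arranged as follows. Section 1 contains two estimates for the Chern–Weil construction, and Section 2 a smoothing procedure for foliated bundles. In Section 3 we prove that, for $0<\alpha\le1$, the map
$$
H^{j}(B\mathrm{GL}(q,\mathbb R);\mathbb Q)\longrightarrow H^{j}(B\Gamma_q^{1+\alpha};\mathbb Q)
\quad\text{is zero for } j>2q/\alpha , \tag{0.1}
$$
and we deduce that, for $q\ge2$,
$$
B\bar\Gamma^r_q \text{ is contractible if and only if } r=1. \tag{0.2}
$$
For $\alpha=1$, statement (0.1) is Bott's bound. It is a special case of a vanishing theorem for arbitrary foliated bundles, and in Section 4 we show that the exponent in that theorem is optimal in an infinite family of cases. Section 5 contains applications.

We state the Chern–Weil construction in the language of Huebschmann [7]. There the characteristic forms of an extension $0\to L'\to L\to L''\to0$ of Lie–Rinehart algebras come from a morphism of coalgebras. This morphism is defined on the exterior coalgebra of $L''$ and is determined by the curvature of an *arbitrary* splitting of the underlying modules. For the extensions used below, the resulting forms are the classical ones.

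A Hölder foliation provides no Bott connection, but it does provide a family of norms on $L''$, obtained by stretching the transverse directions by $1/\varepsilon$. We construct splittings whose curvature has size $\varepsilon^\alpha$ in these norms. On the exterior coalgebra the stretching costs at most $\varepsilon^{-q}$. Hence a characteristic form of degree $2\ell$ has size $\varepsilon^{\ell\alpha-q}$, while its class does not depend on $\varepsilon$.

Several ingredients have precedents. Small curvature is played off against volume in the theory of almost flat bundles [4], [5]. Liu and Zhang [10] proved Bott's theorem for smooth foliations by transverse rescaling. Our smoothing estimates resemble those used for the degree of fractional Sobolev maps [3]. The infinite repetition in Section 4 goes back to Mather [11] and, in Hölder classes, to Tsuboi [17].

Two matters are not settled here. In codimension one there are no rational Pontryagin classes, and we do not decide whether $B\bar\Gamma_1^{1+\alpha}$ is contractible for small $\alpha$. Also, the bundles in Section 4 are not normal bundles, so we do not claim that the bound in (0.1) itself is optimal.

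## 1. Extensions and their curvature

Let $W$ be a smooth manifold, let $A=C^\infty(W,\mathbb C)$, and let $L''$ be the $(\mathbb C,A)$-Lie algebra [13] of complex vector fields. An idempotent $p\in M_N(A)$ defines a projective module $P=pA^N$. Let $L$ consist of the pairs $(D,X)$, where $X\in L''$ and where $D$ is a $\mathbb C$-linear operator on $P$ satisfying $D(as)=aD(s)+X(a)s$. Then
$$
0\longrightarrow \mathrm{End}_A(P)\longrightarrow L\longrightarrow L''\longrightarrow 0 \tag{1.1}
$$
is an extension of Lie–Rinehart algebras. The assignment $X\mapsto(p\circ X,X)$ splits it as an extension of $A$-modules, with curvature
$$
\Omega_p(X,Y)=p\,[Xp,Yp]\,p. \tag{1.2}
$$

By (3.8) and (3.15) of [7], an invariant of degree $\ell$, evaluated on the $\ell$-th cup power of the curvature, is a closed $2\ell$-form whose class does not depend on the splitting. We need only the forms
$$
\tau(\Omega_p)=\mathrm{tr}(\Omega_p^{k_1})\wedge\dots\wedge \mathrm{tr}(\Omega_p^{k_s}),\qquad k_1+\dots+k_s=\ell,\quad k_i\ge1 . \tag{1.3}
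$$
Let $E$ be the image bundle of $p$. The classes $\tau(E)$ of the forms (1.3) span the part of degree $2\ell$ of the subalgebra of $H^*(W;\mathbb C)$ generated by the Chern classes of $E$.

Let $V$ be a Euclidean space, let $V_0$ be a subspace of codimension $q$, and let $\pi$ be the orthogonal projection onto $V_0^\perp$. For $0<\varepsilon\le1$, write
$$
\|v\|_\varepsilon=|v|+\varepsilon^{-1}|\pi v|. \tag{1.4}
$$

**Lemma 1.5.** *Let $\Omega$ be an alternating bilinear form on $V$ with values in $M_N(\mathbb C)$, and suppose that $|\Omega(v,w)|\le\delta\|v\|_\varepsilon\|w\|_\varepsilon$ for all $v,w$. Then the Euclidean norm of $\tau(\Omega)$ is at most $C\delta^\ell\varepsilon^{-q}$, where $C$ depends only on $\dim V$, $N$ and $\ell$.*

*Proof.* The value of $\tau(\Omega)$ on $v_1,\dots,v_{2\ell}$ is a sum of boundedly many products of $\ell$ matrix entries of terms $\Omega(v_a,v_b)$, and each argument occurs once in each product. Hence this value is at most $C\delta^\ell\prod_a\|v_a\|_\varepsilon$ in modulus.

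Take distinct $v_a$ from an orthonormal basis adapted to $V_0\oplus V_0^\perp$. At most $q$ of them lie in $V_0^\perp$, and these have norm (1.4) at most $2/\varepsilon$. The others have norm $1$. ∎

For a matrix $a$ having no eigenvalue on the circle $|z-1|=1/2$, let
$$
\Pi(a)=\frac1{2\pi i}\oint_{|z-1|=1/2}(z-a)^{-1}\,dz .
$$
The map $\Pi$ is holomorphic, its values are idempotents, and it fixes every idempotent. Notice also that (1.2) makes sense for an idempotent of class $C^1$.

**Lemma 1.6.** *Let $\mathcal K$ be a compact set of idempotent matrices, and let $c>0$. There are constants $\delta_0,C>0$ with the following property. Let $\|\cdot\|$ be any norm on a tangent space $T_xW$, and let $e$ and $a$ be matrix functions of class $C^1$ near $x$. Suppose that $e$ is idempotent, that $e(x)\in\mathcal K$, that $\Omega_e$ vanishes at $x$, and that, for some $\delta\le\delta_0$ and all $v$,*
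$$
|d_xe(v)|\le c\|v\|,\qquad |a(x)-e(x)|\le\delta,\qquad |d_x(a-e)(v)|\le\delta\|v\| .
$$
*Then $p=\Pi(a)$ is defined near $x$ and satisfies, at $x$,*
$$
|p-e|\le C\delta,\qquad |\Omega_p(v,w)|\le C\delta\|v\|\,\|w\|.
$$

*Proof.* Choose $\delta_0\le1$ so that the closed $\delta_0$-neighbourhood of $\mathcal K$ lies in the domain of $\Pi$. On this neighbourhood the first two derivatives of $\Pi$ are bounded. Since $e=\Pi(e)$, the first estimate follows. Moreover
$$
d_xp-d_xe=D\Pi_{a(x)}(d_xa-d_xe)+\bigl(D\Pi_{a(x)}-D\Pi_{e(x)}\bigr)\,d_xe ,
$$
whence $|d_x(p-e)(v)|\le C\delta\|v\|$. Substitution into (1.2) gives $|(\Omega_p-\Omega_e)(v,w)|\le C\delta\|v\|\,\|w\|$. ∎

## 2. Foliations and basic bundles

A *foliation* $\mathcal F$ of codimension $q$ on a smooth manifold $W$ is given by an open cover $(U_i)$ and $C^1$ submersions $f_i\colon U_i\to\mathbb R^q$ such that, near each point of $U_i\cap U_j$, we have $f_i=\gamma\circ f_j$ for some $C^1$ diffeomorphism $\gamma$ between open subsets of $\mathbb R^q$. The foliation is *of class $C^{1+\alpha}$* when the derivatives $D\gamma$ are locally $\alpha$-Hölder. For $\alpha=1$ this means that they are locally Lipschitz.

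The kernels of the $df_i$ form a continuous subbundle $T\mathcal F$. We fix a Riemannian metric and define the norms (1.4) on each tangent space with $V_0=T_x\mathcal F$.

A continuous vector bundle $E$ on $W$ is *basic* when, after refinement of the cover, it is given by transition functions $g_{ij}$ which locally have the form $h\circ f_j$. Here $h$ is a continuous matrix function on an open subset of $\mathbb R^q$. We call $E$ *$\alpha$-Hölder* when the functions $h$ are locally $\alpha$-Hölder. The normal bundle of a $C^{1+\alpha}$ foliation is of this kind, with $h=D\gamma$.

More generally, we say that $E$ is *of type $\ell$* when, for each of the functions $h$ and each compact subset $K$ of its domain,
$$
\int_K|h(y+v)-h(y)|^\ell\,dy=o(|v|^q)\qquad (v\to0). \tag{2.1}
$$
An $\alpha$-Hölder basic bundle is of type $\ell$ whenever $\ell\alpha>q$.

**Lemma 2.2.** *Let $g=g_{ij}$ be a transition function of a basic bundle of type $\ell$, and let $K\subset U_i\cap U_j$ be compact. For small $\varepsilon$ there are a matrix function $g^\varepsilon$ of class $C^1$ near $K$ and a measurable function $\delta_\varepsilon\ge0$ on $K$ such that, at every point of $K$,*
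$$
|g^\varepsilon-g|\le\delta_\varepsilon,\qquad |dg^\varepsilon(v)|\le\delta_\varepsilon\|v\|_\varepsilon, \tag{2.2.1}
$$
*and such that, as $\varepsilon\to0$,*
$$
\sup_K\delta_\varepsilon\to0,\qquad \int_K\delta_\varepsilon^\ell=o(\varepsilon^q). \tag{2.2.2}
$$

*Proof.* Choose finitely many smooth functions $\chi_a\ge0$, with compact supports $S_a\subset U_i\cap U_j$, such that $\sum\chi_a=1$ near $K$ and $g=h_a\circ f_j$ near $S_a$. Let $h_a^\varepsilon$ be the convolution of $h_a$ with a standard mollifier supported in the ball of radius $\varepsilon$. For $y\in f_j(S_a)$, put
$$
m_a^\varepsilon(y)=\varepsilon^{-q}\int_{|v|\le\varepsilon}|h_a(y+v)-h_a(y)|\,dv .
$$
The mollifier has integral one and its derivative has integral zero. Hence
$$
|h_a^\varepsilon-h_a|\le Cm_a^\varepsilon,\qquad |dh_a^\varepsilon|\le C\varepsilon^{-1}m_a^\varepsilon .
$$

Let $g^\varepsilon=\sum\chi_a\,(h_a^\varepsilon\circ f_j)$. Since $\sum d\chi_a=0$ near $K$, we have there
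$$
dg^\varepsilon=\sum d\chi_a\,\bigl((h_a^\varepsilon-h_a)\circ f_j\bigr)+\sum\chi_a\,dh_a^\varepsilon\circ df_j .
$$
On $K$ we have $|df_j(v)|\le C|\pi v|$, because $df_j$ is continuous and annihilates $T\mathcal F$. Thus (2.2.1) holds with
$$
\delta_\varepsilon=C\sum_a\mathbf 1_{S_a}\,(m_a^\varepsilon\circ f_j).
$$

By uniform continuity, $m_a^\varepsilon$ tends to zero uniformly. By Jensen's inequality and (2.1),
$$
\int_{f_j(S_a)}(m_a^\varepsilon)^\ell\le C\sup_{|v|\le\varepsilon}\int_{f_j(S_a)}|h_a(y+v)-h_a(y)|^\ell\,dy=o(\varepsilon^q).
$$
Finally, $f_j$ is a $C^1$ submersion, so the image under $f_j$ of the Riemannian measure on $S_a$ has bounded density. This proves (2.2.2). ∎

**2.3. Haefliger structures.** We shall use three standard facts.

(a) For an étale groupoid $\mathcal G$, homotopy classes of $\mathcal G$-cocycles on a finite complex correspond naturally to homotopy classes of maps into the classifying space $B\mathcal G$; see [6].

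(b) A Haefliger structure on a closed manifold $M$ is induced, by a continuous map $M\to W$, from a foliation with the same transverse transition maps on a manifold $W$, its *graph* [6]. Locally $W$ is an open subset of $M\times\mathbb R^q$, with changes of charts $(x,y)\mapsto(x,\gamma(y))$. We give it a smooth structure compatible with its $C^1$ structure. A basic bundle on $M$ is induced from one on $W$ with the same functions $h$.

(c) The rational homology of any space is spanned by images of fundamental classes of closed oriented manifolds [14].

## 3. The vanishing theorem

**Theorem 3.1.** *Let $E$ be a complex basic bundle of type $\ell$ over a foliated manifold of codimension $q$. Then every polynomial in the rational Chern classes of $E$ of cohomological degree $2\ell$ is zero. In particular, this holds when $E$ is $\alpha$-Hölder and $\ell\alpha>q$.*

We begin with some preparations; the proof will be completed after (3.4).

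Passage to the orientation cover is injective on rational cohomology, so we may suppose $W$ oriented. Fix a form $\tau$ of the kind (1.3). By Poincaré duality, it suffices to prove that the class $\tau(E)$ pairs to zero with every closed form $\eta$ of complementary degree with compact support. Fix $\eta$, and let $Z$ be a compact neighbourhood of its support. Constants below depend on these data but not on $\varepsilon$ or on the point of $Z$.

Choose finitely many of the $U_i$ and smooth real functions $\rho_i$, with compact support in $U_i$, such that $\sum\rho_i^2=1$ near $Z$. Since $g_{ij}g_{jk}=g_{ik}$, the block matrix
$$
e=(\rho_i\,g_{ij}\,\rho_j)
$$
is a continuous idempotent near $Z$, and its image is isomorphic to $E$.

Apply Lemma 2.2 to $g_{ij}$ on $K_{ij}=\operatorname{supp}\rho_i\cap\operatorname{supp}\rho_j$. Let $\delta_\varepsilon$ now denote the sum of the resulting functions, each extended by zero. It still satisfies (2.2.2). Put
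$$
a_\varepsilon=(\rho_i\,g^\varepsilon_{ij}\,\rho_j). \tag{3.2}
$$
This is a matrix function of class $C^1$.

We compare $a_\varepsilon$ with the idempotents obtained by freezing the transition functions. For $x\in Z$, let $I(x)$ be the set of indices $i$ with $x\in\operatorname{supp}\rho_i$. Define a smooth matrix function $e^x$ to have the block $\rho_i\,g_{ij}(x)\,\rho_j$ when $i,j\in I(x)$, and zero blocks otherwise. Thus $e^x(x)=e(x)$.

**Lemma 3.3.** *Near $x$, the matrix $e^x$ is idempotent and its curvature is zero.*

*Proof.* Fix $k\in I(x)$. Then $e^x=uw$, where $u$ is the block column $(\rho_i\,g_{ik}(x))_{i\in I(x)}$ and $w$ is the block row $(g_{kj}(x)\,\rho_j)_{j\in I(x)}$. Near $x$ we have
$$
wu=\sum\rho_i^2=1,\qquad w\,du=\sum\rho_i\,d\rho_i=0 .
$$
Hence $e^x$ is idempotent, and the columns of $u$ form a frame of its image. Since $e^x\,du=u\,w\,du=0$, this frame is parallel. ∎

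**Lemma 3.4.** *For $x\in Z$ and $v\in T_xW$,*
$$
|d_xe^x(v)|\le C\|v\|_\varepsilon,\qquad
|a_\varepsilon(x)-e^x(x)|\le C\delta_\varepsilon(x),\qquad
|d_x(a_\varepsilon-e^x)(v)|\le C\delta_\varepsilon(x)\|v\|_\varepsilon .
$$

*Proof.* The first estimate holds because $g_{ij}$ is bounded on $K_{ij}$ and $|v|\le\|v\|_\varepsilon$. The $(i,j)$-block of $a_\varepsilon-e^x$ vanishes near $x$ unless $x\in K_{ij}$. In that case it equals $\rho_i\rho_j\,(g_{ij}^\varepsilon-g_{ij}(x))$, and its derivative at $x$ is
$$
d_x(\rho_i\rho_j)\,\bigl(g^\varepsilon_{ij}(x)-g_{ij}(x)\bigr)+\rho_i(x)\rho_j(x)\,d_xg_{ij}^\varepsilon .
$$
The other two estimates therefore follow from (2.2.1). ∎

*Proof of Theorem 3.1.* By (3.3) and (3.4), and since $\sup\delta_\varepsilon\to0$, Lemma 1.6 applies for small $\varepsilon$ at every $x\in Z$. We take $\mathcal K=e(Z)$ and the norm $\|\cdot\|_\varepsilon$.

Thus $p_\varepsilon=\Pi(a_\varepsilon)$ is an idempotent of class $C^1$ near $Z$. It converges to $e$ uniformly on $Z$, so its image is isomorphic to $E$ over $Z$ for small $\varepsilon$. Its curvature satisfies
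$$
|\Omega_{p_\varepsilon}(v,w)|\le C\delta_\varepsilon\,\|v\|_\varepsilon\|w\|_\varepsilon \quad\text{on } Z.
$$
By Lemma 1.5,
$$
|\tau(\Omega_{p_\varepsilon})|\le C\,\delta_\varepsilon^\ell\,\varepsilon^{-q}\quad\text{on } Z. \tag{3.5}
$$

On the other hand,
$$
\langle\tau(E),\eta\rangle=\int_W\tau(\Omega_{p_\varepsilon})\wedge\eta . \tag{3.6}
$$
Indeed, for a smooth idempotent this is the Chern–Weil construction of Section 1 over the interior of $Z$. For fixed $\varepsilon$ we may approximate $a_\varepsilon$ in the $C^1$ norm by smooth matrix functions and apply $\Pi$. The corresponding forms converge uniformly, which gives (3.6).

Combining (3.5), (3.6) and (2.2.2), we obtain
$$
|\langle\tau(E),\eta\rangle|\le C\varepsilon^{-q}\int_Z\delta_\varepsilon^\ell\longrightarrow0 .
$$
The left-hand side does not depend on $\varepsilon$, so it is zero. ∎

**Corollary 3.7.** *Let $0<\alpha\le1$. The rational Pontryagin ring of the normal bundle of a codimension $q$ Haefliger structure of class $C^{1+\alpha}$ vanishes in degrees greater than $2q/\alpha$. That is, (0.1) holds.*

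*Proof.* By (2.3.c), it suffices to consider structures on closed manifolds. By (2.3.b), it then suffices to consider foliations. Apply Theorem 3.1 to the complexified normal bundle. ∎

**Corollary 3.8.** *Let $q\ge2$ and $0<\alpha\le1$, and let $k=\lfloor q/(2\alpha)\rfloor+1$. Then $B\bar\Gamma_q^{1+\alpha}$ has non-zero reduced rational homology in some degree less than $4k$. Consequently (0.2) holds.*

*Proof.* Consider the fibration of the transversely oriented classifying space over $B\mathrm{GL}^+(q,\mathbb R)$, whose fibre is $B\bar\Gamma_q^{1+\alpha}$. Suppose that the reduced rational homology of the fibre vanishes in degrees less than $4k$. By the Serre spectral sequence, the projection is then injective on rational cohomology in degree $4k$.

However, $p_1^k$ is non-zero on the base because $q\ge2$. It vanishes on the total space by (3.7), because $4k>2q/\alpha$. This is a contradiction.

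The case $r\ge2$ of (0.2) follows in the same way, and the case $r=1$ is Tsuboi's theorem [16]. ∎

## 4. The critical exponent

We now show that the inequality $\ell\alpha>q$ in Theorem 3.1 is not an artefact of the proof.

**Theorem 4.1.** *Let $j,m\ge1$, let $q=jm$ and $\ell=(j+1)m$, and let $0<\alpha<q/\ell$. There is a transversely affine foliation of codimension $q$ which carries an $\alpha$-Hölder basic line bundle whose rational class $c_1^\ell$ is non-zero.*

In particular, Bott's bound $2q$ holds for all $\alpha$-Hölder basic bundles when $\alpha>q/(q+1)$, and it fails when $\alpha<q/(q+1)$.

It suffices to treat the case $m=1$. Indeed, take the product of $m$ examples of codimension $j$, with the external tensor product of their line bundles. One Künneth component of $c_1^\ell$ is then a positive multiple of the product of the $m$ non-zero classes $c_1^{j+1}$. Henceforth let
$$
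n=q+1,\qquad 0<\alpha<q/n .
$$

Let $\mathcal S$ be the étale groupoid of germs $\sigma$ of the maps $y\mapsto\lambda y+y_0$ of $\mathbb R^q$, with $\lambda>0$. Let $\mathcal G$ be the étale groupoid of pairs $(\sigma,u)$, where $u$ is a germ of a real $\alpha$-Hölder function at the source of $\sigma$. Composition is given by
$$
(\sigma,u)(\sigma',u')=(\sigma\sigma',\,u\circ\sigma'+u').
$$
Define $\mathcal G'$ in the same way with functions taking values in $\mathbb R/\mathbb Z$.

A $\mathcal G'$-cocycle gives an affine Haefliger structure and an $\alpha$-Hölder basic line bundle, with transition functions $e^{2\pi iu}$. For a $\mathcal G$-cocycle, the real logarithms and a partition of unity yield a trivialization of this bundle, canonical up to homotopy. The subgroupoid $\mathcal S$, defined by $u=0$, is a retract of $\mathcal G$. Hence, with rational coefficients,
$$
H_*(B\mathcal G)=H_*(B\mathcal S)\oplus H_*(B\mathcal G,B\mathcal S). \tag{4.2}
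$$

Let $F\colon\mathbb R^q\to\mathbb R^n$ be $\alpha$-Hölder with compact support. Sending $(k,y)\in\mathbb Z^n\times\mathbb R^q$ to the pair consisting of the identity and the germ of $k\cdot F$ at $y$ defines a functor into $\mathcal G$. With $T^n$ standing for $B\mathbb Z^n$, we obtain a map of pairs
$$
\theta_F\colon T^n\times(\mathbb R^q,\mathbb R^q\setminus\operatorname{supp}F)\longrightarrow(B\mathcal G,B\mathcal S).
$$
Let $z(F)\in H_{2q+1}(B\mathcal G,B\mathcal S)$ be the image of the orientation class.

**Lemma 4.3.** *For every such $F$, the class $z(F)$ is zero.*

*Proof.* We use three properties of $z$.

(i) If $F$ and $F'$ have disjoint supports, then $z(F+F')=z(F)+z(F')$, by excision.

(ii) If $\varphi(y)=\lambda y+y_0$ with $\lambda>0$, then $z(F\circ\varphi^{-1})=z(F)$. Indeed, the germs $(\varphi,0)$ define a natural transformation, and hence a homotopy of maps of pairs.

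(iii) For a positive integer $b$, we have $z(bF)=b^nz(F)$, since multiplication by $b$ on $T^n$ has degree $b^n$.

Put $\lambda=b^{-1/\alpha}$ and $K=b^n$. Since $n<q/\alpha$, the product $K\lambda^q$ tends to zero as $b\to\infty$. For large $b$ we can therefore choose maps $\varphi_0,\dots,\varphi_K$ as in (ii), of ratio $\lambda$, which send the unit cube $Q$ onto pairwise disjoint cubes in its interior. By (ii), we may suppose that $F$ is supported in $\varphi_0(Q)$.

For a word $w$ in the letters $1,\dots,K$, let $\varphi_w$ be the corresponding composite and $|w|$ the length. Define
$$
G=\sum_w b^{-|w|}\,F\circ\varphi_w^{-1},
$$
the empty word included. The summands are supported in the pairwise disjoint cubes $\varphi_w\varphi_0(Q)$. Since $b\lambda^\alpha=1$, each has the same Hölder seminorm as $F$. At any two given points at most two summands are non-zero, so $G$ is $\alpha$-Hölder. It is supported in $Q$ and satisfies
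$$
G=F+\sum_{i=1}^K(b^{-1}G)\circ\varphi_i^{-1}.
$$
The $K+1$ terms on the right have disjoint supports. By (i), (ii) and (iii),
$$
z(G)=z(F)+K\,z(b^{-1}G)=z(F)+z(G). \qquad ∎
$$

*Proof of Theorem 4.1.* We put a $\mathcal G'$-cocycle on a neighbourhood of the coordinate hyperplanes in $\mathbb{CP}^n$, and use (4.3) to close this neighbourhood up to a cycle.

Let $\Delta$ be the $n$-simplex, with barycentric coordinates $x_0,\dots,x_n$, and let $\mu\colon\mathbb{CP}^n\to\Delta$ be given by $\mu_i=|z_i|^2/\sum_k|z_k|^2$. With $\vartheta=1/(2n+2)$, define a Lipschitz map $H\colon\Delta\to\Delta$ by
$$
H_i(x)=\frac{(x_i-\vartheta)_+}{\sum_k(x_k-\vartheta)_+}.
$$
Thus $H_i$ vanishes near the facet $x_i=0$.

Let $\Delta'$ be the image of $\Delta$ under the homothety of ratio $1/2$ at the barycentre. Let $\varrho\colon\Delta\to\Delta$ be the inverse homothety on $\Delta'$, and the radial projection onto $\partial\Delta$ outside $\Delta'$. Put
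$$
X=\mu^{-1}(\Delta\setminus\operatorname{int}\Delta'),\qquad Y=\mu^{-1}(\Delta'),\qquad \Sigma=X\cap Y\cong T^n\times\partial\Delta,
$$
and let $\xi=H\circ\varrho\circ\mu$.

*Local frames.* Given a point of $\mathbb{CP}^n$, let $J$ be the set of indices of its non-zero coordinates. Choose a small neighbourhood $O$ of the point such that, for $i\notin J$, the germ of $H_i$ is zero at every point of $\varrho\mu(O)$. Write $z_i=|z_i|e^{2\pi it_i}$ for $i\in J$, and choose branches of the differences of the $t_i$ on $O$. Since $\sum\xi_i=1$, the function
$$
\exp\Bigl(2\pi i\sum_{i\in J}\xi_it_i\Bigr)
$$
is homogeneous of degree one under the circle action on $S^{2n+1}$. It is therefore a nowhere vanishing continuous section of $\mathcal O(1)$ over $O$.

Two such sections differ by a factor $\exp(2\pi i\sum k_i\xi_i)$ with locally constant integers $k_i$. Since $\xi_0=1-\sum_{i\ge1}\xi_i$, we may take $k_0=0$. By the choice of the sets $O$, the cocycle identity holds modulo $\mathbb Z$ already for the germs of the functions $\sum k_iH_i$.

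*The cocycle on $X$.* On $X$ the map $\varrho\mu$ takes values in $\partial\Delta$. Let $v_0$ be the vertex $x_0=1$, and choose a locally bi-Lipschitz homeomorphism $\psi\colon\partial\Delta\setminus\{v_0\}\to\mathbb R^q$. The functions $H_1,\dots,H_n$ vanish on an open neighbourhood $O_0$ of $v_0$ in $\partial\Delta$. Hence
$$
F=(H_1,\dots,H_n)\circ\psi^{-1}
$$
is Lipschitz with compact support.

Choose a continuous map $\beta\colon\partial\Delta\to\mathbb R^q$ which agrees with $\psi$ outside a compact neighbourhood $O_1\subset O_0$ of $v_0$. We take $\beta\varrho\mu$ as the transverse coordinate on $X$, with trivial $\mathcal S$-component. As transition germs we take those of $k\cdot F$ outside $O_1$, and the zero germs over $O_0$. These prescriptions agree where both apply. They define a $\mathcal G'$-cocycle on $X$ with line bundle $\mathcal O(1)$.

*The boundary.* Over $Y$ all the coordinates are non-zero. Using branches of $t_i-t_0$ for $1\le i\le n$, the integers $k_i$ form the $\mathbb Z^n$-cocycle of the universal cover of $T^n$. Thus the transition functions have real logarithms forming a cocycle over all of $Y$. Consequently the $\mathcal G'$-cocycle on $\Sigma$ comes from a $\mathcal G$-cocycle, and the resulting trivialization of $\mathcal O(1)|_\Sigma$ extends over $Y$.

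Consider the image of $[\Sigma]$ in $H_{2q+1}(B\mathcal G)$. Its first component in (4.2) is zero, since the underlying $\mathcal S$-cocycle is induced by a map to the contractible space $\mathbb R^q$. Its second component is $\pm z(F)$, which is zero by (4.3). Hence there is a finite complex $Y'\supset\Sigma$, over which the map to $B\mathcal G$ extends, in which $\Sigma$ bounds a rational chain.

*The cycle.* This chain and $X$ together form a rational $2n$-cycle in $X\cup_\Sigma Y'$, a space which maps to $B\mathcal G'$. The line bundle is trivialized over $Y'$. The value of $c_1^n$ on the cycle is therefore the relative Chern number of $\mathcal O(1)$ on $(X,\Sigma)$ with respect to the trivialization above. As that trivialization extends over $Y$, this number equals
$$
\langle c_1(\mathcal O(1))^n,[\mathbb{CP}^n]\rangle=1 .
$$
Thus $c_1^n\ne0$ in $H^{2n}(B\mathcal G';\mathbb Q)$. By (2.3.c) and (2.3.b), this class is non-zero on some foliated manifold. ∎

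## 5. Examples

(1) Let $n$ be odd. The standard contact structure on $\mathbb{CP}^n$ is a plane field of real codimension two with normal bundle $\mathcal O(2)$. Its class $p_1$ is four times the square of the hyperplane class, so $p_1^k\ne0$ for $k=(n-1)/2$. For $q\ge2$, the same planes form a field of codimension $q$ on $\mathbb{CP}^n\times T^{q-2}$. By [15] and [16], this field is homotopic to a $C^1$ foliation. By (3.7), it is not homotopic to a $C^{1+\alpha}$ foliation when $(n-1)\alpha>q$.

Hence, *for every $q\ge2$ and every $\alpha>0$, some closed manifold carries a $C^1$ foliation of codimension $q$ whose tangent field is not homotopic to that of any $C^{1+\alpha}$ foliation.*

(2) Consider a flat bundle of closed oriented surfaces with holonomy of class $C^{1+\alpha}$. Its vertical tangent bundle is the normal bundle of a Haefliger structure of codimension two, and the Euler class satisfies $e^2=p_1$. By (3.7), $e^{2k}=0$ rationally whenever $k\alpha>1$.

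The Miller–Morita–Mumford class $\kappa_i$ is the fibre integral of $e^{i+1}$, and so it vanishes rationally for $i\ge2\lfloor1/\alpha\rfloor+1$. For $\alpha>1/2$ this is the range $i\ge3$ found by Morita [12] for smooth holonomy.

(3) Let $q\ge2$ and $2k\alpha>q$. An argument of Bott and Heitsch [2] now applies in class $C^{1+\alpha}$. For each prime $p$, rotation in a plane gives a map $B(\mathbb Z/p)\to B\Gamma_q^{1+\alpha}$ under which the integral class $p_1^k$ pulls back to a generator of $H^{4k}(\mathbb Z/p;\mathbb Z)$. Thus $p_1^k$ has infinite order, although it vanishes rationally. By the universal coefficient theorem, $H_{4k-1}(B\Gamma_q^{1+\alpha};\mathbb Z)$ is not finitely generated.

(4) Condition (2.1) does not require Hölder continuity. Let $h$ be continuous and locally of Sobolev class $W^{1,q}$, and let $\ell>q$. Then
$$
\int_K|h(y+v)-h(y)|^\ell\,dy\le\sup_{y\in K}|h(y+v)-h(y)|^{\ell-q}\cdot C|v|^q=o(|v|^q).
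$$
Hence Bott's theorem holds, with its original bound $2q$, for $C^1$ foliations whose transverse transition maps are locally of class $W^{2,q}$.
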